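# Random products and groups of rational maps in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the logarithm of the degree of a random composition of dominant rational maps, centered and divided by $\sqrt n$, converges in law. The dimension and characteristic are arbitrary, and we assume no invertibility, irreducibility or spectral gap. The limit is a last-passage functional of a Brownian motion. We also prove a limit theorem for the first dynamical degree. The same method gives an alternative of Tits type for groups of birational maps, and shows that finitely generated groups of zero entropy have polynomial degree growth.

## 1. Introduction

Let $X$ be a normal projective variety of dimension $d\ge2$ over an algebraically closed field, and let $L$ be an ample divisor. For a dominant rational self-map $f$ put
$$\deg_k(f)=((f^*L)^k\cdot L^{d-k}),\qquad \deg=\deg_1,\qquad \lambda_1(f)=\lim_n\deg(f^n)^{1/n}.$$
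Let $\mu$ be a countably supported probability measure on such maps, with
$$\int(\log\deg f)^{p_0}\,d\mu(f)<\infty\quad\text{for some }p_0>2.\tag{1.1}$$
Let $f_n=g_1\circ\cdots\circ g_n$, where the $g_i$ are independent with law $\mu$. By Kingman's theorem, $\frac1n\log\deg f_n$ and $\frac1n\log\deg_2f_n$ converge almost surely to constants $\ell$ and $\ell^{(2)}$.

### Previous results

For birational maps of $\mathbb P^2$, Maher and Tiozzo [MT] proved that $\ell>0$ in the non-elementary case. Dang and Tiozzo [DT] proved a central limit theorem there, with Gaussian or folded Gaussian limit, assuming $\int\sqrt{\deg}\,d\mu<\infty$. These results, like Cantat's Tits alternative [Ca], use a hyperbolic space that is specific to surfaces. In higher dimension the law of large numbers was known (Hindes [Hi]), and [DT] points out that little else was known beyond monomial maps.

For a single map in any dimension there is substantial recent progress [DF, Xi]. In particular Hu [Hu] proved $\deg(f^n)=O(n^{2(d-1)}\lambda_1(f)^n)$. For groups of *automorphisms* there is Zhang's theorem of Tits type [Zh], which extends work of Dinh and Sibony [DS]. For random matrices, limit laws are known under reductivity assumptions [BQ] or when the top exponent is simple [BM].

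### New results

Gaussian variables and Brownian motions below are centered and may be degenerate.

**Theorem A.** *Under (1.1), $(\log\deg f_n-n\ell)/\sqrt n$ converges in law. There are a Brownian motion $(B_i)_{i\in I}$, with $I$ finite and possibly correlated coordinates, and a set $\mathcal C$ of words in $I$ of length at most $d$, such that the limit is*
$$\max_{i_1\cdots i_k\in\mathcal C}\ \ \max_{0=t_0\le\dots\le t_k=1}\ \sum_{l=1}^k\big(B_{i_l}(t_l)-B_{i_l}(t_{l-1})\big).\tag{1.2}$$
*If $\ell^{(2)}<2\ell$, the limit is Gaussian.*

**Theorem B.** *Under (1.1), there is $q\ge1$ such that $(\log\lambda_1(f_n)-n\ell)/\sqrt n$ converges in law along each residue class modulo $q$. Each limit is a finite mixture of maxima of finitely many jointly Gaussian variables. In particular $\frac1n\log\lambda_1(f_n)\to\ell$ in probability. If $\mu(\mathrm{id})>0$, one can take $q=1$. If $\ell^{(2)}<2\ell$, the whole sequence converges to the Gaussian of Theorem A.*

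**Theorem C.** *A countable subgroup $\Gamma\subset\operatorname{Bir}(X)$ satisfies exactly one of the following.*

*(a) It contains a nonabelian free subgroup whose nontrivial elements all have $\lambda_1>1$.*

*(b) There are a finite-index subgroup $\Gamma_0$ and homomorphisms $\psi_1,\dots,\psi_r:\Gamma_0\to\mathbb R$, $r\le d$, with $\log\lambda_1=\max_j\psi_j$ on $\Gamma_0$. Their common kernel is $\{g\in\Gamma_0:\lambda_1(g)=1\}$.*

*In case (a), $\ell>0$ for every $\mu$ satisfying (1.1) whose support generates $\Gamma$ as a semigroup.*

**Theorem D.** *If $\Gamma\subset\operatorname{Bir}(X)$ is finitely generated and $\lambda_1=1$ on $\Gamma$, then $\deg g$ is bounded by a polynomial in the word length of $g$.*

Theorem D extends the zero-entropy case of Hu's theorem from cyclic groups to all finitely generated groups, though without an explicit exponent. We do not treat the degrees $\deg_k$ for $k\ge2$, and we do not prove that the image of $(\psi_j)$ in (b) is discrete.

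Residue classes are needed in Theorem B. Let $\mu$ be uniform on two monomial involutions of $\mathbb P^2$ whose product has $\lambda_1>1$. Then $\lambda_1(f_n)=1$ for odd $n$, while even $n$ give a nondegenerate folded Gaussian. (This case must be excluded from [DT, Theorem A(ii)].)

### Method

The Hodge index theorem yields an approximate Cramer rule, so nef classes behave like vectors in a space of dimension $d$. Passing to ultrapowers produces a substitute for a Jordan–Hölder filtration (§§2–3). Each factor contributes a Brownian motion (§4). A nonsplit extension reflects one limit process on another (§§5–6). An avalanche principle then gives the remaining theorems (§§7–8).

The axioms of §2 are those of Lorentzian forms [BH], also used in [Hu]. Lemma 2.1 is an exchange inequality of the kind studied in [BHKL], and (2.4) is a reverse Khovanskii–Teissier inequality, compare [HX]. The degenerate case of the Hodge index theorem is used as in [DS]. The dyadic argument in §4 is related to [MS], and the avalanche principle originates in [GS]. We prove the versions we need.

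## 2. Hodge cones

A *Hodge cone of rank* $d\ge1$ is a convex cone $N\ni0$ spanning a real vector space, with a symmetric $d$-linear form $(\alpha_1\cdots\alpha_d)$ and a base class $L\in N$, such that:

* the form is nonnegative on $N$, and $(L^d)>0$;
* for $\alpha_3,\dots,\alpha_d\in N$, the form $q(x,y)=(xy\alpha_3\cdots\alpha_d)$ has at most one positive eigenvalue on each finite-dimensional subspace.

We scale the form so that $(L^d)=1$ and put $|\alpha|=(\alpha L^{d-1})$. A class is *nonzero* if $|\alpha|>0$, and a *unit* class if $|\alpha|=1$. Write $\alpha\le\beta$ if $(\alpha c)\le(\beta c)$ for all products $c$ of $d-1$ elements of $N$. The symbols $\lesssim,\asymp$ hide positive constants that may depend on the fixed cones and measure, but not on varying maps, classes or times.

Our main example is the cone of nef classes in $\varinjlim N^1(X')_{\mathbb R}$, where $X'$ runs over the normal projective birational models of $X$. The second axiom is the Hodge index theorem; see [Hu, §2] for arbitrary characteristic.

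For $q$ as above and $x,y,u\in N$ we have
$$q(x,y)\,q(u,u)\le2\,q(x,u)\,q(y,u).\tag{2.1}$$
Indeed, if $q(u,u)=1$, write $x=au+x'$ and $y=bu+y'$ with $x',y'\perp u$. The form $-q$ is positive semidefinite on $u^\perp$, with $-q(x',x')\le a^2$ and $-q(y',y')\le b^2$. Now apply Cauchy–Schwarz.

**Lemma 2.1 (Cramer's rule).** *For $\alpha_0,\dots,\alpha_d\in N$,*
$$(\alpha_1\cdots\alpha_d)\,\alpha_0\le4^{d-1}\sum_{j=1}^d(\alpha_0\cdots\widehat{\alpha_j}\cdots\alpha_d)\,\alpha_j .$$

We call $\alpha_1,\dots,\alpha_d$ the *basis* in this inequality.

*Proof.* The case $d=1$ is trivial. For $d\ge 2$, test the inequality on $c=\beta c'$ with $\beta\in N$. Adding $\varepsilon L$ to all classes, we may assume all products are positive. Rescaling the $\alpha_j$, we may assume that the $d+1$ products omitting one $\alpha_j$ equal $1$. Renumber $\alpha_1,\dots,\alpha_d$ so that $P=(\beta\alpha_1\cdots\alpha_{d-1})$ is the largest product of $\beta$ with $d-1$ of them.

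For $1\le j<d$, let $q_j$ be the bilinear form obtained by fixing the $\alpha_i$ with $i\ne0,j,d$. With $u=\alpha_j+\alpha_d$ we have $q_j(u,u)\ge2=q_j(\alpha_0,u)$. So (2.1) gives $q_j(\alpha_0,\beta)\le2q_j(\beta,u)\le4P$. Induction, applied to the form $(\beta\,\cdots)$ of rank $d-1$, gives
$$P\,(\alpha_0c)\le4^{d-2}\sum_{j<d}q_j(\alpha_0,\beta)(\alpha_jc)\le4^{d-1}P\sum_{j<d}(\alpha_jc).\qquad\square$$

In particular
$$(\beta^d)\,\alpha\lesssim(\alpha\beta^{d-1})\,\beta,\qquad\alpha\lesssim|\alpha|L.\tag{2.2}$$

### Morphisms

A *morphism* between Hodge cones of equal rank is a linear map $g$ that sends cone into cone and multiplies the form by a constant $\chi(g)>0$. Put
$$\rho(g)=\sup_{|\alpha|=1}|g\alpha|,\qquad D_k(g)=((gL)^kL^{d-k}),\qquad M(g)=|\log\chi(g)|+\sup_{|\alpha|=1}\big|\log|g\alpha|\big|.$$
For a self-morphism put $\lambda(g)=\lim\rho(g^n)^{1/n}$.

Applying (2.2) to $g\alpha$ and $g(\beta+\varepsilon L)$ shows that $\alpha\le\beta$ implies $g\alpha\lesssim g\beta$. Hence
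$$\rho(g)\asymp|gL|,\qquad D_{k+1}(g)\lesssim\rho(g)D_k(g),\qquad\chi(g)|\alpha|\lesssim\rho(g)^{d-1}|g\alpha|.\tag{2.3}$$
So $\chi=D_d\lesssim\rho^d$, and the subadditive function $M$ satisfies $1+M\asymp1+|\log\rho|+|\log\chi|$. Moreover
$$D_k(gh)\lesssim D_k(g)D_k(h).\tag{2.4}$$
To see this, put $P_{i,j}=((ghL)^iL^j(gL)^{d-i-j})$. Then (2.1) gives $P_{i+1,j+1}P_{i,j}\le2P_{i+1,j}P_{i,j+1}$. Multiply over $0\le i<k$ and $0\le j<d-k$.

In the main example $f^*$ is a morphism, $(f\circ g)^*=g^*f^*$, $\rho(f^*)\asymp\deg f$ and $\chi(f^*)\ge1$. So (1.1) says that $M\in L^{p_0}(\mu)$.

### Flats

The *rank* of $\theta\in N$ is the largest $w$ with $(\theta^wL^{d-w})>0$. The *flat* generated by $\theta$ is
$$W=\langle\theta\rangle=\{\alpha\in N:\alpha\le C\theta\text{ for some }C\}.$$
We say it has rank $w$. Every product with more than $w$ factors in $W$ vanishes.

For $0<w<d$ we obtain two Hodge cones, after normalizing their forms:

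* $W$, with form $(\alpha_1\cdots\alpha_wL^{d-w})$ and base class $\theta$;
* the *quotient* $Q=N/W$, which is $N$ with form $(\theta^w\beta_1\cdots\beta_{d-w})$ and base class $L$.

Their norms and other invariants carry subscripts $W,Q$. If $w=d$ we take $\theta=L$ and $|\cdot|_Q=0$. Cramer's rule with basis $\theta,\dots,\theta,L,\dots,L$ shows that $|\alpha|_W\asymp|\alpha|$ on $W$, and that
$$\alpha\lesssim|\alpha|\,\theta+|\alpha|_Q\,L\qquad(\alpha\in N).\tag{2.5}$$
Therefore $\alpha\in W\iff|\alpha|_Q=0\iff\operatorname{rk}(\alpha+\theta)=w$.

It follows that a strict inclusion of flats increases rank. Also, a nonempty set that is closed under sums, and contains $\langle\alpha\rangle$ whenever it contains $\alpha$, is a flat: any element of maximal rank generates it. So intersections and preimages of flats are flats. Every subset spans a flat, generated by a finite sum of its elements.

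Morphisms preserve rank, because $gL$ and $L$ bound each other up to constants. Hence $g\langle\theta\rangle:=\langle g\theta\rangle$ defines an injective map on flats.

**Lemma 2.2.** *Let $0<w<d$. A morphism $g:N\to N'$ induces morphisms $W\to gW$ and $N/W\to N'/gW$. With generators of $W$ and $gW$ fixed,*
$$\rho_W(g)\asymp|g\theta|,\qquad\rho_W(g)+\rho_Q(g)\lesssim\rho(g),\qquad|g\alpha|\lesssim\rho_W(g)|\alpha|+\rho(g)|\alpha|_Q.\tag{2.6}$$
*For self-morphisms preserving $W$ we have $\chi=\chi_W\chi_Q$, $\ M_W+M_Q\lesssim1+M$, $\ \lambda=\max(\lambda_W,\lambda_Q)$, and*
$$\rho(gh)\lesssim\rho_W(g)\rho(h)+\rho(g)\rho_Q(h),\qquad D_2\gtrsim\rho_W\rho_Q+D_{2,Q}.\tag{2.7}$$

*Proof.* Consider $P=(\alpha_1\cdots\alpha_w\beta_1\cdots\beta_{d-w})$ with $\alpha_i\in W$ and $\beta_j\in N$. Fixing all variables except $\alpha_i,\beta_j$ gives a form $q$ that vanishes on $W\times W$. Then $q(\alpha,\beta)q(\alpha',\beta')=q(\alpha,\beta')q(\alpha',\beta)$ for $\alpha,\alpha'\in W$, since otherwise these four vectors would have a Gram matrix of signature $(2,2)$.

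So for $\alpha_i\in W+\varepsilon\theta$ and $\beta_j\in N+\varepsilon L$, all mixed differences of $\log P$ between an $\alpha_i$ and a $\beta_j$ vanish. Letting $\varepsilon\to0$,
$$P=(\theta^wL^{d-w})\,(\alpha_1\cdots\alpha_w)_W\,(\beta_1\cdots\beta_{d-w})_Q.$$
This factorization, in source and target, shows that $g$ induces morphisms and that $\chi=\chi_W\chi_Q$. It also gives $D_2(g)\gtrsim(g\theta\cdot\theta^{w-1}\cdot gL\cdot L^{d-w-1})\asymp\rho_W(g)\rho_Q(g)$.

The other inequalities in (2.6) and (2.7) follow from (2.5) and $\theta\lesssim L$. The bound on $M_W,M_Q$ follows from $\chi=\chi_W\chi_Q$, $\chi_W\lesssim\rho_W^w$ and $\chi_Q\lesssim\rho_Q^{d-w}$. Finally (2.7), applied to $g^ng^n$, gives $\lambda^2\le\lambda\max(\lambda_W,\lambda_Q)$. $\square$

### Ultrapowers

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Let $N^\omega$ be the cone of norm-bounded sequences in $N$, with the $\omega$-limit of the form. It is a Hodge cone containing $N$. Morphisms extend to it with the same $\rho,\chi,D_k,M$.

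Let $G$ be a countable monoid acting on $N$ by morphisms. The ultrapower has the following compactness property.

**(S)** *Given unit classes $v_k\in N^\omega$ and a countable set $\Sigma\subset N^\omega$, there are a unit class $v$ and a subsequence along which each product of classes from $Gv_k\cup\Sigma$ converges to the corresponding product for $v$.*

This is the usual diagonal argument. Include $L$ in $\Sigma$ and pass to a subsequence along which the countably many products converge. Write $v_k=(v_{k,n})_n$. Choose decreasing sets $A_k\in\omega$, with empty intersection, on which the first $k$ products for $v_{k,n}$ are within $1/k$ of those for $v_k$. Let $v$ have $n$-th term $v_{k,n}$ for $n\in A_k\setminus A_{k+1}$, and $0$ for $n\notin A_1$.

## 3. Towers

A *finite-index submonoid* of $G$ is the kernel $G_0$ of a homomorphism $\pi$ onto a finite group. A flat is *periodic* if its orbit is finite. A periodic flat is invariant under a finite-index submonoid.

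Periodicity means the same for $G$ and $G_0$. Indeed, let $\mathcal U$ be a finite $G_0$-invariant set of flats. If $\pi(g)=\pi(g')$, choose $h$ with $hg,hg'\in G_0$. Then $hg\,\mathcal U=\mathcal U=hg'\mathcal U$, so $g\,\mathcal U=g'\mathcal U$ by injectivity.

A *minimal flat* is a minimal nonzero periodic flat. A *tower* for $N$ is a sequence
$$N_1=N^\omega,\qquad N_{j+1}=(N_j/W_j)^\omega,\qquad W_r=N_r,$$
in which $W_j$ is a $G$-invariant minimal flat of $N_j$. Write $w_j,\rho_j,\chi_j$ for the invariants of $W_j$. Then
$$\sum w_j=d,\qquad\prod\chi_j=\chi,\qquad\lambda=\max_j\lambda_{W_j}.\tag{3.1}$$

Inductively on the rank, call $N$ *resolved* if one of the following holds.

1. $N^\omega$ has two distinct invariant minimal flats, and both quotients are resolved.
2. $N^\omega$ has exactly one minimal flat $W$. It is invariant, and either $W=N^\omega$ or $N^\omega/W$ is resolved.

A resolved cone has a tower, and remains resolved for any finite-index submonoid. By induction on the rank, every cone becomes resolved after finitely many passages to finite-index submonoids.

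### Random walks

Let $\mu$ be a probability measure whose support generates $G$, with $M\in L^{p_0}(\mu)$. Fix $p\in(2,p_0)$. Put
$$Z_{s,t}=g_t\cdots g_{s+1},\quad Z_t=Z_{0,t},\quad a(s,t)=\log\rho(Z_{s,t}),\quad a(t)=a(0,t),\quad\ell(N)=\lim a(n)/n.$$
Define $a_W,a_Q,a_j$ and $\ell_j=\ell(W_j)$ likewise. By (2.6) and (2.7), $\ell(N)=\max(\ell(W),\ell(Q))$. So $\ell(N)=\max_j\ell_j$ along a tower.

Observing the walk at its returns to $G_0$ gives a random walk whose step law generates $G_0$. The return time $T$ has exponential tails, and
$$\Big\|\sum_{i\le T}(1+M(g_i))\Big\|_{p_0}\le\|1+M\|_{p_0}\sum_i\mathbb P(T\ge i)^{1/p_0}<\infty.\tag{3.2}$$
We may repeat this finitely often, and then make the walk *lazy* ($\mu(1)\ge\frac12$) by inserting identity steps at random. The result is an *induced walk* $Z'_k=Z_{\tau_k}$, where $\tau_k/k$ tends almost surely to some $\vartheta\in(0,\infty)$. Its exponents are the original ones multiplied by $\vartheta$.

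## 4. The walk on a minimal flat

In §§4–5 the measure $\mu$ is lazy. In the next three statements, $N$ is an ultrapower and $W=\langle\theta\rangle$ is an invariant minimal flat of rank $w$.

**Lemma 4.1.** *For each $\delta>0$ there is $C_\delta$ such that, for every $v\in N$ and every $n$, with probability at least $1-\delta$,*
$$\rho_W(Z_n)|v|\le C_\delta\big(|Z_nv|+\rho(Z_n)|v|_Q\big).\tag{4.1}$$
*There is also a finite set $S\subset G$ with $\rho_W(g)|v|\lesssim\max_{h\in S}|ghv|$ for all $g\in G$ and $v\in W$.*

*Proof. Step 1: the orbit of a nonzero $v\in W$ lies in no finite union of flats strictly contained in $W$.* Finite unions of flats satisfy the descending chain condition, so there is a smallest one, $Y$, containing $Gv$. Since $Y\cap g^{-1}Y$ is another, $gY\subset Y$. So $G$ permutes the flats of largest rank in $Y$. They are periodic, nonzero and contained in $W$, hence equal to $W$.

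Consequently, for any $m$ there are $h_1,\dots,h_m\in G$ such that any $w$ of the $h_iv$ span $W$. Just choose each $h_iv$ outside all proper subflats of $W$ spanned by some of its predecessors.

*Step 2.* Let $q_k$ be the supremum of $\mathbb P(Z_kv\in U)$ over unit $v\in W$ and flats $U\subsetneq W$. It decreases to a limit $q$, and we claim $q=0$.

Choose $(v_k,U_k)$ with $\mathbb P(Z_kv_k\in U_k)\to q$. If $b=\mu^{*t}(h)>0$, then
$$\mathbb P(Z_kv_k\in U_k)\le b\,\mathbb P(Z_{k-t}hv_k\in U_k)+(1-b)q_{k-t}.$$
Laziness gives $\|\mu^{*k}-\mu^{*(k-t)}\|_1\to0$. Hence $\mathbb P(Z_khv_k\in U_k)\to q$ for every $h\in G$.

By (S), pass to a subsequence with limit $v\in W$, and take $h_1,\dots,h_m$ for $v$ as in Step 1. Spanning $W$ means that a certain product is positive, so any $w$ of the $h_iv_k$ span $W$ for large $k$. Then fewer than $w$ of the $Z_kh_iv_k$ lie in $U_k$. Taking expectations gives $mq\le w$. As $m$ is arbitrary, $q=0$.

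*Step 3.* Fix $k$ with $q_k<\delta/2$ and a finite set $S$ with $\mu^{*k}(S)>1-\delta/2$. Let $H\subset S$ have $\mu^{*k}$-measure at least $\delta/2$, and put $\beta=\sum_{h\in H}hv$. For unit $v\in W$, the class $\beta$ has rank $w$. By (S), there is $c>0$ such that $(\beta^wL^{d-w})\ge c$ for all unit $v\in N$ with $|v|_Q\le c$.

By (2.5), $\beta\lesssim\theta+|v|_QL$, so $(\theta\beta^wL^{d-w-1})\lesssim|v|_Q$ if $w<d$. Cramer's rule with basis $\beta,\dots,\beta,L,\dots,L$ gives $\theta\lesssim\beta+|v|_QL$. This is also true, trivially, if $|v|_Q>c$. Thus for all $g\in G$ and all unit $v$,
$$\rho_W(g)\le C\big(\max_{h\in H}|ghv|+\rho(g)|v|_Q\big),$$
with one constant $C$ for the finitely many sets $H$. This proves the last assertion of the lemma.

It also shows that the $h\in S$ with $\rho_W(g)>C(|ghv|+\rho(g)|v|_Q)$ have total measure less than $\delta/2$. Take $g=Z_{k,n}$ and $h=Z_k$. For $h\in S$ we have $hL\asymp L$ and $h\theta\asymp\theta$, so $\rho(gh)\asymp\rho(g)$ and $\rho_W(gh)\asymp\rho_W(g)$. This proves (4.1) for $n\ge k$. Enlarging $C_\delta$ covers $n<k$. $\square$

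For nonzero $v\in W$ put $\Delta_n(v)=a_W(n)-\log(|Z_nv|_W/|v|_W)\ge0$.

**Lemma 4.2.** *Uniformly in $v$, the variable $\sup_n\Delta_n(v)$ is tight and $\|\Delta_n(v)\|_p\lesssim n^{1/p}$.*

*Proof.* Let $s$ be a stopping time. Choose a unit $u\in W$, depending on $Z_s$, with $\log|Z_su|_W\ge a_W(s)-1$. For $t\ge s$,
$$0\le a_W(s)+a_W(s,t)-a_W(t)\le1+\Delta'_{t-s}(Z_su),\tag{4.2}$$
where $\Delta'$ refers to the walk restarted at $s$.

By (4.1), there is $R$ with $\mathbb P(\Delta_n(v)>R)\le\delta$ for all $n,v$. Let $T$ be the first time at which $\Delta_T(v)>2R+1$. On $\{T\le n\}$, (4.2) shows that $\Delta_n(v)\ge\Delta_T(v)-R-1>R$ with conditional probability at least $1-\delta$. Hence $\mathbb P(T<\infty)\le\delta/(1-\delta)$, which is tightness.

Now take $\delta=1/3$, and restart at time $T$ with the vector $Z_Tv$, repeatedly. The number $J$ of restarts satisfies $\mathbb P(J\ge j)\le2^{-j}$. Since $\Delta_t(v)\le\Delta_s(v)+\Delta'_{t-s}(Z_sv)$,
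$$\Delta_n(v)\le(J+1)\big(2R+1+2\max_{i\le n}M_W(g_i)\big).$$
Hölder's inequality and $p<p_0$ finish the proof. $\square$

By (4.2), for a stopping time $s$ we may replace $a_W(s,t)$ by $a_W(t)-a_W(s)$, with an error whose supremum over $t$ is uniformly tight. We use this without further comment.

**Proposition 4.3.** *We have $\|a_W(n)-n\ell(W)\|_p\lesssim\sqrt n$. For finitely many such flats, possibly in different cones, the processes $(a_W(\lfloor nt\rfloor)-nt\,\ell(W))/\sqrt n$ converge jointly, locally uniformly in law, to a Brownian motion.*

*Proof.* By (4.2) and Lemma 4.2, the additivity defect of $a_W$ on two adjacent intervals of length at most $n$ has $L^p$ norm $O(n^{1/p})$. Summing over the scales $2^in$ gives $0\le\mathbb Ea_W(n)-n\ell(W)\lesssim n^{1/p}$.

Cut $[0,n]$ at the multiples of $2^i$, and let $A_i$ be the sum of $a_W$ over the pieces. Then $A_i-A_{i+1}$ is a sum of at most $n/2^i$ independent defects. By the Marcinkiewicz–Zygmund inequality, its centered $L^p$ norm is $O(\sqrt n\,2^{-i(1/2-1/p)})$. Summing, the same bound holds for $A_i-a_W(n)$.

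Taking $i=0$ proves the moment bound. For fixed $i$, the vector formed by the sums $A_i$ of the various flats satisfies the classical central limit theorem. Letting $i\to\infty$ gives a joint Gaussian limit for the $a_W(n)$. Increments over disjoint intervals are independent up to defects, so the finite-dimensional laws converge. An increment of the centered process over $[s,t]$ has $L^p$ norm $O(\sqrt{t-s})$, and Kolmogorov's criterion gives tightness. $\square$

**Lemma 4.4.** *If a cone $N$ has a tower and $\ell(N)\le0$, then for $0<\tau\le1$,*
$$\Big\|\max_{s\le t\le n,\ t-s\le\tau n}a(s,t)\Big\|_p\lesssim\tau^{1/2-1/p}\sqrt n.$$

*Proof.* Put $u_n=\|a(n)^+\|_p$. By (2.7), Proposition 4.3 and induction along the tower, $u_{2n}\le2^{1/p}u_n+C\sqrt n$. Since $p>2$, we get $u_{2^i}\lesssim2^{i/2}$. The maximum of $a^+$ over the dyadic intervals of length $2^i$ in $[0,n]$ therefore has norm $O((n/2^i)^{1/p}2^{i/2})$. Any interval is a union of at most two dyadic intervals of each length, and $a$ is subadditive. Sum over $2^i\le\tau n$. $\square$

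## 5. Nonsplit extensions

In this section $N$ has a tower, $\ell(N)=\ell_1=0$, and $W_1$ is the *only* minimal flat of $N_1$.

A nonzero $v\in N_1$ defines a class in each $N_j$. Put $x_j(t)=\log|Z_tv|_{N_j}$ and $x_{r+1}=-\infty$. After multiplying the norms by constants, $x_1\ge x_2\ge\cdots$.

"With high probability" (w.h.p.) means with probability tending to $1$, *uniformly in $v$*. By this uniformity, a statement that holds w.h.p. may be applied after each of a bounded number of stopping times.

**Proposition 5.1.** *For every $\varepsilon>0$, w.h.p. $x_1(t)-x_1(0)\ge a_1(t)-\varepsilon\sqrt n$ for all $t\le n$.*

By (2.6), for $s\le t$,
$$x_j(t)\le\max\{x_j(s)+a_j(s,t),\ x_{j+1}(s)+a(s,t)\}+C\le x_j(s)+a(s,t)+C'.\tag{5.1}$$
By (4.1), for given $s\le t$, with probability at least $1-\delta$,
$$x_j(s)+a_j(s,t)\le\max\{x_j(t),\ x_{j+1}(s)+a(s,t)\}+C_\delta.\tag{5.2}$$

**Lemma 5.2.** *Suppose $\ell_j=0$ and $x_j(0)$ is finite, and let $\eta,\varepsilon>0$. W.h.p., $|x_j(t)-x_j(0)-a_j(t)|\le\varepsilon\sqrt n$ for every $t\le n$ such that $x_j-x_{j+1}\ge\eta\sqrt n$ on $[0,t)$.*

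*Proof.* Let $\kappa=\min(\eta,\varepsilon)/10$ and cut $[0,n]$ into $m$ nearly equal blocks. For $m$ large and fixed, with probability close to $1$, both $a(s,t)$ and $|a_j(t)-a_j(s)|$ are at most $\kappa\sqrt n$ within every block. This follows from Lemma 4.4 and Proposition 4.3.

Consider a block $[s,s']$ with $x_j(s)-x_{j+1}(s)\ge\eta\sqrt n$. For large $n$, the terms involving $x_{j+1}$ in (5.1) and (5.2) cannot be the relevant ones. Thus $x_j(s')-x_j(s)=a_j(s')-a_j(s)+O_{\mathbb P}(1)$. For $t$ in this block, (5.1) gives
$$x_j(s')-\kappa\sqrt n-C'\le x_j(t)\le x_j(s)+\kappa\sqrt n+C'.$$
Sum over the at most $m$ blocks concerned. $\square$

We prove the following statement by induction on $j$. The case $j=r$ is Proposition 5.1.

**$(P_j)$** *Let $\eta,\varepsilon>0$. Let $\zeta$ be the minimum of $n$ and the first time at which $x_1-x_{j+1}<\eta\sqrt n$. W.h.p., $x_1(t)-x_1(0)\ge a_1(t)-\varepsilon\sqrt n$ for all $t\le\zeta$.*

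Lemma 5.2 gives $(P_1)$. Assume $(P_{j-1})$. We may suppose $x_j$ is finite, since otherwise $(P_{j-1})$ already applies at all times. Put
$$y=x_1-x_j\ge0,\qquad z=x_j-x_{j+1},\qquad Y=a_1-a_j.$$
There are three cases:

* **(I)** $\ell_j=0$ and the Brownian limit of $Y$ is zero;
* **(II)** $\ell_j=0$ and that limit is nondegenerate;
* **(III)** $\ell_j<0$.

Let $T(R,R')$ be the supremum over $v$ of the expected first time at which $y\ge R$ or $z<R'$.

**Lemma 5.3.** *There is $C$ such that, for large $R$ and $R'\ge CR$, we have $T(R,R')\le CR^2$ in case (II) and $T(R,R')\le CR$ in case (III).*

*Proof.* We first show that for each $R_0$, $T(R_0,R')$ is bounded for large $R'$. It suffices to find a finite $S\subset G$ such that every $v$ with $z(v)$ sufficiently large has $y(gv)\ge R_0$ for some $g\in S$.

If there is no such set, there are unit classes $v_k$ with $z(v_k)\to\infty$ such that, for each $g$, $y(gv_k)<R_0$ for large $k$. By (S) and (2.6), a limit $v\in N_1$ satisfies $|gv|\lesssim\rho_j(g)$ for all $g$. The flat spanned by $Gv$ is invariant and nonzero, so it contains the unique minimal flat $W_1=\langle\theta\rangle$. Thus $\theta\lesssim\sum_{h\in H}hv$ for a finite set $H$, and
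$$\rho_1(g)\lesssim\sum_{h\in H}|ghv|\lesssim\rho_j(g).$$
Then $Y$ is bounded above, which is false in cases (II) and (III).

*Case (II).* Let $\Lambda\ge2$ and $R$ be integers, and $n=\Lambda^2R^2$. By the reflection principle, the event
$$\min_{t\le n}Y(t)\ge-R/4,\qquad Y(n)\ge\Lambda R$$
has limiting probability at least $2c/\Lambda$ as $R\to\infty$, with $c>0$ independent of $\Lambda$.

Start with $y\ge R$, and let $R'\ge R$. By $(P_{j-1})$ and Lemma 5.2, w.h.p. $y(t)\ge R+Y(t)-R/4$ whenever $t\le n$ and both $y\ge R/2$ and $z\ge R'$ on $[0,t)$. On the event above, $y$ therefore stays at least $R/2$ and reaches $\Lambda R$ by time $n$, unless $z$ first falls below $R'$. So such an attempt succeeds with probability at least $c/\Lambda$ when $R\ge R_0(\Lambda)$. Repeating attempts gives
$$T(\Lambda R,R')\le(\Lambda/c)\big(T(R,R')+\Lambda^2R^2\big).$$
Fix $\Lambda\ge2/c$, so that $\Lambda/c\le\Lambda^2/2$, and iterate from $R_0$.

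*Case (III).* Start with $y\ge R$ and $z\ge R'\ge8R$, and put $t=\lceil8R/|\ell_j|\rceil$. By (5.1) and Lemma 4.4, w.h.p. $x_j\le x_j(0)+R/4$ on $[0,t]$, and $x_j(t)\le x_j(0)-7R$. Apply $(P_{j-1})$ with $n=R^2$. W.h.p., $x_1(s)\ge x_1(0)-R/4$ whenever $s\le t$ and $y\ge R/2$ on $[0,s)$. So $y$ stays at least $R/2$, and $y(t)\ge4R$. For large $R$ this has probability at least $1/2$, which gives $T(4R,R')\le2T(R,R')+CR$. Iterate from a large $R_0$. $\square$

*Proof of $(P_j)$ in cases (I) and (II).* Fix a small $\kappa<\eta/4$. Divide $[0,\zeta]$ into alternating *high* and *low* periods, beginning with a possibly empty high period. A high period ends when $y<\kappa\sqrt n$. A low period ends when $y\ge2\kappa\sqrt n$. For now, stop after $k=\lceil\kappa^{-3/2}\rceil$ low periods.

During high periods $(P_{j-1})$ applies. During low periods $z\ge\eta\sqrt n/2$, so Lemma 5.2 applies to $x_j$. A completed low period increases $y$ by at least $\kappa\sqrt n$, and an incomplete one decreases it by at most $\kappa\sqrt n$. Hence w.h.p., until we stop,
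$$x_1(t)-x_1(0)\ge a_1(t)-I(t)+(\nu(t)-2)\kappa\sqrt n.\tag{5.3}$$
Here $\nu(t)$ counts the completed low periods, and $I(t)$ is the sum of the increments of $Y$ during low periods up to time $t$.

In case (I), $\max|I|=o_{\mathbb P}(\sqrt n)$. In case (II), Lemma 5.3 bounds the expected total length of the $k$ low periods by $O(k\kappa^2n)=O(\kappa^{1/2}n)$. Therefore
$$\limsup_n\ \sup_v\ \mathbb P\big(\max|I|\ge\varepsilon\sqrt n/2\big)\lesssim\kappa^{1/2}/\varepsilon^2.$$
To justify this, take a joint subsequential limit of the rescaled process $Y$ and the $2k$ rescaled endpoints of the low periods. Future increments of $Y$ are independent of the past up to a tight error. So the limit is a Brownian motion in a filtration for which the limiting endpoints are stopping times, and Doob's inequality applies.

Finally, $x_1(t)-x_1(0)\le a(t)$, and $\max_{t\le n}(a(t)-a_1(t))=O_{\mathbb P}(\sqrt n)$. Since $k\kappa\to\infty$ as $\kappa\to0$, (5.3) shows that the limiting probability of completing $k$ low periods tends to $0$ with $\kappa$. Outside that event, (5.3) holds up to $\zeta$. Let $\kappa\to0$. $\square$

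*Proof of $(P_j)$ in case (III).* Fix a small $\kappa<\eta/4$. Let $t_0$ be the minimum of $\zeta$ and the first time at which $y\ge2\kappa\sqrt n$. By Lemma 5.3, $\mathbb Et_0\lesssim\kappa\sqrt n$. By Wald's identity, the total variations of $x_1$ and $a_1$ on $[0,t_0]$ have expectation $O(\kappa\sqrt n)$. In view of $(P_{j-1})$, it remains to show that w.h.p. $y\ge\kappa\sqrt n$ on $[t_0,\zeta)$.

Put $b=\lfloor\tau n\rfloor$ and consider the grid $t_0+b\mathbb N$. For $\tau$ small and $n$ large, with probability close to $1$, the following hold for all grid points $s$ and all $s\le t\le\min(n,s+2b)$:

* $a(s,t)\le\kappa\sqrt n/4$;
* $a_j(s,t)\le-2\kappa\sqrt n$ if $t\ge s+b$;
* $x_1(t)\ge x_1(s)-\kappa\sqrt n/4$ if $y\ge\kappa\sqrt n$ on $[s,t)$, by $(P_{j-1})$.

Suppose $t\le\zeta$ is the first time after $t_0$ with $y(t)<\kappa\sqrt n$. If $t<t_0+b$, take $s=t_0$. Otherwise take a grid point $s$ with $b\le t-s\le2b$. In both situations (5.1) gives $x_j(t)\le x_1(s)-\frac74\kappa\sqrt n+C$. So $y(t)\ge\frac32\kappa\sqrt n-C$, a contradiction for large $n$. $\square$

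This proves Proposition 5.1.

## 6. Proof of Theorem A

Let $G$ be the free monoid on the support of $\mu$, and let the letter $f$ act on nef classes by $e^{-\ell}f^*$. Then $\ell(N)=0$ and $a(n)=\log\deg f_n-n\ell+O(1)$.

**Claim.** *Suppose the walk is lazy, $N$ is resolved and $\ell(N)=0$. Then $a(n)=F(n)+o_{\mathbb P}(\sqrt n)$, where*
$$F(n)=\max_{i_1\cdots i_k\in\mathcal C}\ \max_{0=t_0\le\dots\le t_k=n}\ \sum_l\big(a_{i_l}(t_l)-a_{i_l}(t_{l-1})\big).$$
*The letters index finitely many invariant minimal flats of exponent zero, and the words have length at most the rank of $N$.*

We argue by induction on the rank, replacing $N$ by $N^\omega$.

*Two minimal flats.* Let $U,U'$ be the two invariant minimal flats in the definition of a resolved cone. Their intersection is invariant, hence zero. By (S), $|v|\asymp|v|_{N/U}+|v|_{N/U'}$. So $a=\max(a_{N/U},a_{N/U'})+O(1)$. Discard a quotient of negative exponent, if there is one, and take the union of the sets of words.

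*One minimal flat $W$.* If $W=N$ there is nothing to prove. Otherwise put $Q=N/W$ and $t_i=\lfloor in/m\rfloor$. Iterate (2.6) along this grid, starting from $L$, and use Lemma 4.4. We get
$$a(n)\le\max\Big\{a_W(n),\ \max_{0\le i<m}\big[a_Q(t_i)+a_W(n)-a_W(t_{i+1})\big]\Big\}+E_{m,n},\tag{6.1}$$
where $E_{m,n}/\sqrt n\to0$ in probability as $n\to\infty$ and then $m\to\infty$. Also $a\ge\max(a_W,a_Q)-C$. When $\ell(Q)=0$, induction supplies a functional $F_Q$, whose rescaling has a continuous limit by Proposition 4.3. There are three possibilities.

* If $\ell(W)<0$, only the term $i=m-1$ matters in (6.1). So we can take $F=F_Q$.
* If $\ell(Q)<0$, only $a_W(n)$ and the term $i=0$ matter. So we can take $F=a_W$.
* If both exponents vanish, apply Proposition 5.1 at time $t_i$ to $Z_{t_i}L$. It gives $a(n)\ge a_Q(t_i)+a_W(n)-a_W(t_i)-o_{\mathbb P}(\sqrt n)$. With (6.1), and letting $m\to\infty$, we can take
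$$F(n)=\max_{t\le n}\big[F_Q(t)+a_W(n)-a_W(t)\big].$$
This amounts to appending the letter $W$ to every word.

The Claim follows.

In general, apply the Claim to an induced walk $Z'_k=Z_{\tau_k}$ for which $N$ is resolved. Let $k(n)$ be the last $k$ with $\tau_k\le n$, so $k(n)/n\to1/\vartheta$. By (3.2), $a(n)=a'(k(n))+o_{\mathbb P}(\sqrt n)$. With $k_\pm=\lfloor(1\pm\varepsilon)n/\vartheta\rfloor$, subadditivity gives, with probability tending to $1$,
$$a'(k_+)-a'(k(n),k_+)\le a'(k(n))\le a'(k_-)+a'(k_-,k(n)).$$
Using Lemma 4.4 and letting $\varepsilon\to0$, we obtain $a(n)=F(\lfloor n/\vartheta\rfloor)+o_{\mathbb P}(\sqrt n)$. Proposition 4.3 now gives (1.2).

Suppose finally that $\ell^{(2)}<2\ell$, so that $D_2(Z_n)$ decays exponentially. Along any tower, (2.7) gives $D_2\gtrsim\rho_i\rho_j$ for $i<j$. So exactly one exponent $\ell_j$ is zero. The first two possibilities above did not use uniqueness of the minimal flat. Applied along the tower, they give
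$$a'(k)=a'_j(k)+o_{\mathbb P}(\sqrt k).\tag{6.2}$$
Hence the limit is Gaussian. $\square$

## 7. Dynamical degrees

A *system* is a family of Hodge cones of a common rank $w$, indexed by a finite set that $G$ permutes transitively, with morphisms $g:W^j\to W^{gj}$ compatible with composition. A single cone with a $G$-action is a system.

The *index* of a system is the largest $e\in\{1,\dots,w\}$ such that $D_e\gtrsim\rho^e$ for all these morphisms. Put $\gamma=D_{e+1}/\rho^{e+1}$ if $e<w$, and $\gamma=0$ if $e=w$. Then $\gamma\lesssim1$ and $\inf\gamma=0$.

**Lemma 7.1 (avalanche principle).** *For $0<\varepsilon<1$ there are $c,\gamma_0>0$ with the following property. If composable morphisms $A_1,\dots,A_n$ of the system satisfy $\gamma(A_i)\le\gamma_0$ and $\rho(A_{i+1}A_i)\ge\varepsilon\rho(A_{i+1})\rho(A_i)$, then*
$$\rho(A_n\cdots A_1)\ge c^n\prod\rho(A_i).$$

*Proof.* Put $P_i=A_i\cdots A_1$. We show by induction that $\rho(P_i)\ge c\rho(A_i)\rho(P_{i-1})$; this holds for $i=1$ if $c\le1$. Assume it for $i$, and put $x=A_iL/\rho(A_i)$ and $y=P_iL/\rho(P_i)$. Then $x,y\lesssim L$, $\ y\lesssim x/c$, and $(y^eL^{w-e})\gtrsim1$. If $e<w$, then also $(xy^eL^{w-e-1})\lesssim c^{-e}\gamma_0$.

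Cramer's rule gives $x\lesssim y+c^{-e}\gamma_0L$. Applying $A_{i+1}$,
$$\varepsilon\rho(A_{i+1})\le C\big(\rho(P_{i+1})/\rho(P_i)+c^{-e}\gamma_0\,\rho(A_{i+1})\big),$$
where $C\ge1$ depends only on the system. Take $c=\varepsilon/(2C)$ and $\gamma_0=c^{e+1}$. $\square$

**Lemma 7.2.** *For a lazy walk on an invariant minimal flat of an ultrapower, $\gamma(Z_n)\to0$ almost surely.*

*Proof.* Choose $g$ with $\gamma(g)\le\varepsilon$. By Lemma 4.1, for each $A\in G$ there is $h\in S$ with $\rho_W(ghA)\gtrsim\rho_W(g)\rho_W(A)$. Then $\gamma(ghA)\le C\varepsilon$ by (2.4), with $C$ independent of $g$ and $A$. From any position $A$, the walk reaches $ghA$ in bounded time with probability bounded below. So there is an almost surely finite stopping time $T$ with $\gamma(Z_T)\le C\varepsilon$. By (2.4), (4.2) and Lemma 4.2, with probability at least $1-\delta$ we have $\gamma(Z_n)\le C_\delta\varepsilon$ for all $n\ge T$. Let $\varepsilon\to0$, then $\delta\to0$. $\square$

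### Proof of Theorem B

Keep the normalization of §6, so that $\lambda(Z_n)=e^{-n\ell}\lambda_1(f_n)$. We must now keep track of cosets, so we build towers equivariantly.

Start with the system $\{N\}$. Given a system, take ultrapowers and choose a nonzero flat with finite orbit, of least possible rank. Its orbit is a system of flats. Unless these flats are the whole cones, their quotients form a system of smaller rank, and we continue with it.

This produces a finite $G$-set $J$ of flats $W^j$. Let $\pi:G\to\Phi$ be the homomorphism onto the permutation group induced on $J$. Put $m=|\Phi|$ and $G_0=\ker\pi$. By the periodicity argument of §3, each $W^j$ is a minimal flat for $G_0$, and each belongs to a $G_0$-tower. So (3.1) gives
$$\lambda(g)^m=\max_{j\in J}\lambda_{W^j}(g^m).\tag{7.1}$$
Write $\rho^j(g)$ and $\gamma^j(g)$ for the invariants of $g:W^j\to W^{gj}$. The index of $W^j$ for $G_0$ equals that of its system. Indeed, composing on both sides with elements of a fixed finite set turns any morphism of the system into an element of $G_0$ acting on $W^j$, and increases $\gamma$ by at most a bounded factor.

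Let $Z'$ be the induced lazy walk on $G_0$, and write $Z_n=h_nZ'_{k(n)}$. The probability that $h_n$ consists of $s$ steps is at most the probability that the return time exceeds $s$. So $h_n$ lies in a fixed finite set with probability arbitrarily close to $1$. Lemmas 4.2 and 7.2 and Proposition 4.3 therefore give, for the original walk:

1. $\rho^j(Z_n)|v|/|Z_nv|$ is tight, uniformly in $n$ and in nonzero $v\in W^j$;
2. $\gamma^j(Z_n)\to0$ in probability;
3. for $j$ in $J_0=\{j:\ell(W^j)=0\}$, the variables $\log\rho^j(Z_n)/\sqrt n$ converge jointly to a Gaussian vector $(\xi_j)$, while for other $j$ they tend to $-\infty$.

The set $J_0$ is nonempty. It is $G$-invariant because, for fixed $g_1$, we have $\rho^j(Z_n)\asymp\rho^{g_1j}(Z_{1,n})$.

Split $Z_n=AA'$ into two independent halves. By 1 and 2, for small $\varepsilon$ and large $n$, with probability close to $1$, the sequence $A',A,A',A,\dots$ satisfies the hypotheses of Lemma 7.1 from every starting index. Here each of the two junctions $AA'$ and $A'A$ is handled by conditioning on its right factor. Put $\phi_n=\pi(Z_n)$. Lemma 7.1, submultiplicativity and (7.1) give
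$$\log\lambda(Z_n)=\max_{j\in J}\frac1m\sum_{s=0}^{m-1}\log\rho^{\phi_n^sj}(Z_n)+O_{\mathbb P}(1).$$

The Markov chain $\phi_n$ on $\Phi$ is irreducible; let $q$ be its period. Deleting the last $k$ steps changes each $\log\rho^j(Z_n)$ by a tight amount. For large $k$, these steps nearly equidistribute $\phi_n$ on its cyclic class, whatever the past. So along a residue class modulo $q$,
$$\frac{\log\lambda(Z_n)}{\sqrt n}\ \Longrightarrow\ \max_{j\in J_0}\frac1m\sum_{s=0}^{m-1}\xi_{\phi^sj},$$
where $\phi$ is uniform on the corresponding cyclic class and independent of $\xi$.

If $\mu(\mathrm{id})>0$, then $q=1$. If $\ell^{(2)}<2\ell$, then (6.2) shows that all $\xi_j$, $j\in J_0$, coincide with the limit in Theorem A. $\square$

## 8. Groups of birational maps

### Proof of Theorem C

Let the opposite group of $\Gamma$ act on nef classes by pullback, so that $\chi=1$. Choose a normal finite-index subgroup $\Gamma_0$ that has a tower, and put $\psi_j=\frac1{w_j}\log\chi_j$. Then
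$$\sum_jw_j\psi_j=0,\qquad\log\lambda_{W_j}\ge\psi_j,\qquad d\log\lambda_1\ge\sum_jw_j\log\lambda_{W_j}.\tag{8.1}$$

Suppose every $W_j$ has index $w_j$. Then $\rho_j\asymp e^{\psi_j}$, and (3.1) and (8.1) give (b).

Suppose instead that some $W=W_j$ has index less than $w=w_j$. By (2.3), $\chi_W/\rho_W^w\lesssim\gamma$. So for every lazy walk generating $\Gamma_0$ and satisfying (1.1), Lemma 7.2 gives
$$a_W(n)-\psi_j(Z_n)\to+\infty\quad\text{almost surely}.\tag{8.2}$$

*A free subgroup.* Choose such a walk that is symmetric, and let $A_1,\dots,A_4$ be independent copies of $Z_n$. Take $\varepsilon$ small and then $n$ large. By Lemmas 4.1 and 7.2 and (8.2), with positive probability:

* every product $A_i^{\pm1}A_k^{\pm1}$ with $i\ne k$ satisfies the junction inequality of Lemma 7.1;
* every $A=A_i^{\pm1}$ satisfies $\gamma(A)\le\gamma_0$ and $c\rho_W(A)>e^{\psi_j(A)}$.

Let $g$ be a nontrivial cyclically reduced word in $A_1A_2$ and $A_3A_4$. As a word in the $A_i^{\pm1}$, its cyclically adjacent letters have different indices. Lemma 7.1, applied to its powers, gives $\log\lambda_W(g)>\psi_j(g)$. By (8.1), $\lambda_1(g)>1$. This proves (a).

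*Positivity of $\ell$.* Passing to the induced walk, we may assume that $\mu$ is lazy and generates $\Gamma_0$. The functions $\varphi_v(g)=|gv|_W/|v|_W$, for nonzero $v\in W$, form a compact metrizable space under pointwise convergence, by (S). The group acts continuously on it by $h\varphi_v=\varphi_{hv}$. Draw $\varphi_v$ from an ergodic stationary measure.

Then $\log\varphi_v(Z_n)-\psi_j(Z_n)$ is a sum of integrable ergodic stationary increments. It tends to $+\infty$ almost surely, by (8.2) and Lemma 4.2. By Kesten's theorem [Ke], such increments have positive mean. So $\ell_j>\int\psi_j\,d\mu$, while $\ell_i\ge\int\psi_i\,d\mu$ for all $i$. Hence $d\ell\ge\sum w_i\ell_i>0$.

Finally, (a) and (b) exclude each other. Under (b) all commutators in $\Gamma_0$ have $\lambda_1=1$, whereas a nonabelian free subgroup meets $\Gamma_0$ in a nonabelian group. So (a) holds exactly in the second case above. $\square$

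### Proof of Theorem D

We are in the first case of the preceding proof, with all $\psi_j=0$. So every $\rho_j$ is bounded on the finitely generated group $\Gamma_0$. It suffices to bound degrees on $\Gamma_0$. By descending induction along the tower, we need only show that *if $\rho_W$ is bounded and $\rho_Q$ grows polynomially, then $\rho$ grows polynomially.*

Let $W=\langle\theta\rangle$ have rank $w$, and let $Q$ have rank $s$. Let $\Gamma_0(n)$ be the ball of radius $n$, and put
$$m(n)=\max_{g\in\Gamma_0(n)}|gL|,\qquad V(n)=\max_{h_i\in\Gamma_0(n)}(\theta^w\cdot h_1L\cdots h_sL).$$
Then $V$ grows polynomially. Let $\beta_i=h_iL$ realize $V(n)$, put $t=V(2n)/V(n)\ge1$, and let $\alpha=gL$ with $g\in\Gamma_0(2n)$. Replacing one $\beta_i$ by $\alpha$ in $(\theta^w\beta_1\cdots\beta_s)$ gives at most $tV(n)$.

Apply Cramer's rule to $\theta$ for the form $(\theta^{w-1}\cdots)$, with basis $\alpha,\beta_1,\dots,\beta_s$, and test on $L^s$. This gives
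$$(\theta^{w-1}\alpha\beta_1\cdots\beta_s)\lesssim t\,V(n)\,m(2n).$$
Now apply Cramer's rule to $\alpha$ for the full form, with basis $\theta,\dots,\theta,\beta_1,\dots,\beta_s$:
$$\alpha\lesssim t\big(\beta_1+\dots+\beta_s+m(2n)\,\theta\big).$$
Apply an element of $\Gamma_0(kn)$, $k\ge 1$. Since $\rho_W$ is bounded, we get $m((k+2)n)\lesssim t\,m((k+1)n)$. The cases $k=1,2$ give
$$m(4n)\lesssim\Big(\frac{V(2n)}{V(n)}\Big)^2m(2n).$$
Over $n=1,2,4,\dots$ this telescopes to $m(2^{i+1})\lesssim C^iV(2^i)^2$. So $m$ grows polynomially. $\square$
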